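\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}

\title{Nearly Tight Approximability of Minimum Monotone Satisfying Assignment as a Function of Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, almost tightly, how the approximability of Circuit Minimum Monotone Satisfying Assignment (MMSA) depends on the depth of the circuit. For circuits of depth $t$ with $N$ gates and variables, we give a deterministic $N^{1-\delta}$-approximation with $\delta=2^{-O(\sqrt t\log t)}$. The best previous guarantee, due to Chlamt\'a\v{c}, Makarychev and Vakilian, had $\delta=\Theta(2^{-t/2})$.

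We also prove that no efficient algorithm achieves more than $\delta=2^{-\Omega(\sqrt t)}$, provided that there is a local pseudorandom generator with polynomial stretch, or that the Dense-vs-Random conjecture holds against circuits. The strongest earlier evidence for large constant depth was a sketched integrality gap with $\delta=O((\log t)/t)$. Under either assumption, the optimal exponent therefore satisfies $\log(1/\delta)=t^{1/2+o(1)}$.
\end{abstract}

\section{Introduction}

This paper is about \emph{Circuit Minimum Monotone Satisfying Assignment}, the problem of making a monotone circuit true as cheaply as possible. It originates in work on proof complexity~\cite{ABMP01} and on assembly sequencing~\cite{GM97}.

\begin{definition}
An instance of MMSA$_t$ is a circuit of depth at most $t$ made of AND and OR gates, each with an arbitrary positive number of inputs. The root is an AND gate, and the two types of gate alternate along every path. A solution is a set of variables that makes the root true when exactly these variables are set to $1$. We seek a solution of minimum cardinality $\opt$, and write $N$ for the total number of gates and variables.
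\end{definition}

\paragraph{Background.}
The problems MMSA$_t$ form a hierarchy whose second level is Set Cover and whose third level is Red-Blue Set Cover~\cite{CDKM00}. The minimization version of Label Cover lies between the third and fourth levels~\cite{DS04}. Taking all variables is always an $N$-approximation, and the basic question is how much can be saved at each level. Let
\[
\delta_t=\sup\{\delta:\ \text{MMSA}_t\text{ has a polynomial-time }O(N^{1-\delta})\text{-approximation}\}.
\]
Chlamt\'a\v{c}, Makarychev and Vakilian~\cite{CMV23} were the first to show that $\delta_t>0$ for every $t$. Their lower bound on $\delta_t$ decays exponentially in $t$, while their evidence for an upper bound decays only about as fast as $1/t$. We show that, under either of two well-studied assumptions, the truth lies strictly between these rates.

\subsection{Related work}

Elkin and Peleg~\cite{EP07} approximated Red-Blue Set Cover with $m$ sets to within $\tilde O(m^{1/2})$. This was improved to $\tilde O(m^{1/3})$ in~\cite{CMV23}, which also gives an $\tilde O(N^{1/3})$-approximation for MMSA$_4$ and proves $\delta_t\ge\frac13 2^{3-\lceil t/2\rceil}$ for all $t\geq4$. We know of no later improvement in the dependence on $t$. Guruswami, Lin, Ren and Zheng~\cite{GLRZ26} recently studied the parameterized version of the hierarchy.

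As for lower bounds, Dinur and Safra~\cite{DS04} proved that MMSA$_3$ is NP-hard to approximate within $2^{\log^{1-o(1)}N}$. Polynomial lower bounds have come from conjectures about planted dense subgraphs. Charikar, Naamad and Wirth~\cite{CNW16} obtained $N^{1/3-\eps}$ for circuits of unrestricted depth, and~\cite{CMV23} obtained roughly $m^{1/4}$ for depth three. For large constant depth, \cite{CMV23} sketches an integrality gap of $N^{1-O((\log t)/t)}$ for a semidefinite relaxation strengthened by Sherali--Adams.

\subsection{Our Results}

Our first result is an unconditional algorithm.

\begin{theorem}\label{thm:alg}
Let $t\ge1$, $\ell=\lceil\sqrt t\,\rceil$ and $\delta=\frac12(4\ell)^{-3\ell}$. There is a deterministic $N^{1-\delta}$-approximation algorithm for MMSA$_t$. For fixed $t$, it runs in time $N^{O(1/\delta)}$.
\end{theorem}

The algorithm is combinatorial. We may assume that $\opt\le k\approx N^\delta$, since otherwise the trivial solution is good enough. We move up the circuit, grouping the gates of each level so that those satisfied by the optimum lie in few groups. We keep two groupings at once.

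A coarse group, or \emph{region}, is named by one variable, and the optimum needs only $k$ regions. However, if regions are used to pay for gates, the logarithm of their cost grows by a constant factor at every level. A fine group, or \emph{package}, is named by a sequence of $O(t)$ packages from the level below. The logarithm of the cost of packages grows much more slowly, but the number of packages that the optimum needs is raised to the power $O(t)$ at every level. Either grouping alone leads to a bound exponential in $t$. We pay with packages, and every $\sqrt t$ levels we discard them and restart from the regions. Each of the two losses is then only $t^{O(\sqrt t)}$.

Buying variables of high degree is also the starting point of~\cite{EP07,CMV23}. Naming a group by a short sequence of elements of the optimum is in the spirit of the log-density algorithms~\cite{BCCFV10,CDM17} and of the fingerprints of Kleitman and Winston~\cite{KW82}.

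Our second result shows that the square root is inherent. Its two alternative hypotheses are stated in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:hard}
Assume that there is a local pseudorandom generator with polynomial stretch (Assumption~\ref{as:prg}), or that Dense-vs-Random is hard for circuits (Assumption~\ref{as:dvr}). Then there is $c>0$ such that, for all sufficiently large $t$, no polynomial-time algorithm approximates MMSA$_t$ within a factor of $N^{1-2^{-c\sqrt t}}$. This remains true for randomized algorithms, and when $N$ counts wires as well.
\end{theorem}

The reduction starts from a random depth-two \emph{layer} on $q$ variables. In such a layer we can undetectably plant a way to shrink a solution of size $z$ to size $z^\rho$, for a constant $\rho<1$. A stack of $L$ layers has optimum $\Omega(q)$ when it is random and $q^{\rho^L}$ when it is planted. This gap is nearly linear in the number of variables, but the stack has $q^{O(1)}$ gates. We therefore substitute $L$ stacks into one another, letting $\log q$ decrease geometrically. The resulting circuit has depth $O(L^2)$ and almost as many variables as gates.

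Stacking dense subgraph instances is the idea behind the integrality gap of~\cite{CMV23}; see also the recursion in~\cite{CNW16}. We also borrow from Umans~\cite{Uma99} the hashing of many variables into few, and from Applebaum~\cite{App13} the use of logarithmically many copies of a local generator side by side.

Together, the two theorems give, under either assumption,
\[
2^{-O(\sqrt t\log t)}\ \le\ \delta_t\ \le\ 2^{-\Omega(\sqrt t)}.
\]
Equivalently, an $N^{1-\eps}$-approximation first becomes impossible at depth $\log^2(1/\eps)$, up to a factor of $O((\log\log(1/\eps))^2)$. We leave open whether the factor $\log t$ can be removed. Our bounds are asymptotic in $t$, and for small depths the guarantees of~\cite{CMV23} are better than Theorem~\ref{thm:alg}.

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up notation and states the hardness assumptions. Theorem~\ref{thm:alg} is proved in Section~\ref{sec:alg}, and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}.

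\section{Preliminaries}\label{sec:prelim}

For the algorithm, we arrange the circuit in levels $V_0,\dots,V_t$, each of size at most $N$. The level $V_0$ consists of the variables, and $V_t$ consists of the root alone. Every gate $g\in V_{i+1}$ has at most $N$ \emph{clauses}. Each clause is a subset of $V_i$, and $g$ is true when each of its clauses contains a true node.

To obtain this form, let the height of a node be the length of the longest path from it to a variable. For $i<t$, put in $V_i$ a copy of every node of height at most $i$. Consider the copy in $V_i$ of a node $v$, where $i\geq1$. If $v$ has height less than $i$, its only clause consists of the copy of $v$ in $V_{i-1}$. If $v$ is an OR gate of height $i$, its only clause consists of the copies of its inputs. If $v$ is an AND gate of height $i$, it has one singleton clause for each input.

\paragraph{Notation.}
For $S\subseteq V_0$, let $\Sat_i(S)\subseteq V_i$ be the set of nodes that $S$ makes true. This set is monotone in $S$. We write $[q]=\{1,\dots,q\}$, and $\log$ denotes the binary logarithm.

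\paragraph{Hardness assumptions.}
Both assumptions concern polynomial-size circuits. The first is standard in cryptography~\cite{IKOS08,App13,JLS21}, and its main candidates go back to Goldreich~\cite{Gol00}.

\begin{assumption}[Local generator with polynomial stretch]\label{as:prg}
There are constants $r\geq1$ and $\tau>0$, and functions $F_k:\{0,1\}^k\to\{0,1\}^{\lceil k^{1+\tau}\rceil}$ in which every output bit depends on at most $r$ input bits, with the following property. For every constant $b$ and all sufficiently large $k$, no circuit of size $k^b$ distinguishes $F_k(x)$, for uniform $x$, from a uniform string with advantage more than $k^{-b}$.
\end{assumption}

Composing the generator with itself a constant number of times preserves pseudorandomness and constant locality. We may therefore assume that $F_k$ has $k^5$ output bits.

The second assumption is the case of log-densities $1/2$ and $1/3$ in the Dense-vs-Random conjecture for graphs~\cite{BCCFV10,CDK12,CDM17}. The conjecture is usually stated for algorithms, and we need it for circuits. Call an $n$-vertex graph \emph{$\kappa$-dense} if some set of at most $n^\kappa$ vertices spans at least $n^{4\kappa/3}$ edges.

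\begin{assumption}[Dense-vs-Random]\label{as:dvr}
For all constants $\kappa\in(0,1/2)$ and $b$ there is $\eta>0$ with the following property. For all sufficiently large $n$, no circuit of size $n^b$ rejects every $\kappa$-dense graph and accepts $G(n,n^{-1/2})$ with probability at least $1-\eta$.
\end{assumption}

\section{Approximation Algorithm for MMSA\texorpdfstring{$_t$}{t}}\label{sec:alg}

Throughout this section, $k$ is an integer with $k\ge 1+\ln N$ and $k\geq 2$. We look for a small solution under the promise that $\opt\le k$.

We begin with the one subroutine that the algorithm uses. Fix a set of gates $\cG\subseteq V_{i+1}$ and a set $Z\subseteq V_i$, which we think of as already true. A clause is \emph{open} if it is disjoint from $Z$. For a gate $g$ and a set $A\subseteq V_i$, let $w(g,A)$ be the fraction of the open clauses of $g$ that meet $A$, with $w(g,A)=0$ if $g$ has no open clause. Define
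\[
\load(A)=\sum_{g\in\cG}w(g,A).
\]
Both $w$ and $\load$ depend on $Z$, and both are subadditive in $A$.

Given a family $\cF$ of subsets of $V_i$ and a threshold $\Delta>0$, the procedure $\textsc{Greedy}(\cG,\cF,\Delta)$ starts from an initial set $Z$. As long as some $A\in\cF$ has $\load(A)\ge\Delta$, it picks one such $A$ and adds its elements to $Z$.

\begin{lemma}\label{lem:greedy}
$\textsc{Greedy}(\cG,\cF,\Delta)$ picks at most $k|\cG|/\Delta$ sets. When it stops, every $A\in\cF$ has $\load(A)<\Delta$.
\end{lemma}

\begin{proof}
Let $u(g)$ be the number of open clauses of $g$, and consider the potential $\sum_{g\in\cG}\sum_{j=1}^{u(g)}1/j$. Initially it is at most $(1+\ln N)|\cG|\le k|\cG|$. Closing $x$ of the $u(g)$ open clauses of $g$ lowers it by at least $x/u(g)$. Hence picking $A$ lowers it by at least $\load(A)\ge\Delta$. The second statement is the stopping condition.
\end{proof}

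Next we describe what the algorithm maintains at each level.

\begin{definition}\label{def:summary}
Let $a\ge1$ and $c,s\ge0$ be integers. An \emph{$(a,c,s)$-summary} of level $i$ consists of the following:
\begin{itemize}
\item A set $B\subseteq V_0$ of \emph{bought} variables.
\item A list of at most $N^a$ \emph{packages}. A package is a set $P\subseteq V_i$ together with a \emph{support} $T_P\subseteq V_0$, such that $|T_P|\le k^c$ and $P\subseteq\Sat_i(B\cup T_P)$.
\item For every variable $x\in V_0$, a \emph{region} $D_x\subseteq V_i$ with $|D_x|\le k^s$.
\end{itemize}
We require that for every $S\subseteq V_0$ with $|S|\le k$, the \emph{residual set} $\Sat_i(S)\setminus\Sat_i(B)$ be contained
\begin{enumerate}
\item[(R)] in $\bigcup_{x\in S}D_x$, and
\item[(P)] in the union of some $k^a$ or fewer packages.
\end{enumerate}
\end{definition}

By (P), deleting from the regions all nodes that lie in no package preserves (R). We always do so, and thus every member of a region lies in some package. Level $0$ has a $(1,0,0)$-summary, in which $B=\emptyset$ and each singleton $\{x\}$ serves as a package, as its own support, and as the region $D_x$.

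The following observation is the only way in which the unknown solution enters the analysis.

\begin{observation}\label{obs:heavy}
Let $Z\supseteq\Sat_i(B)$, and suppose that $A_1,\dots,A_m$ cover $\Sat_i(S)\setminus\Sat_i(B)$. If $g\in\Sat_{i+1}(S)$ has an open clause, then $w(g,A_j)\ge1/m$ for some $j$.
\end{observation}

\begin{proof}
Every open clause of $g$ contains a node of $\Sat_i(S)$. This node is outside $Z$, so it lies in some $A_j$. Hence $\sum_jw(g,A_j)\ge1$.
\end{proof}

Our main lemma moves a summary up by one level.

\begin{lemma}\label{lem:advance}
Let $\lambda\ge1$ be an integer. From an $(a,c,s)$-summary of level $i$ we can compute, in time $N^{O(\lambda a)}$, an $(a',c',s')$-summary of level $i+1$ with
\[
a'=\lambda a+1,\qquad s'=s+c+4,\qquad c'=c+a+1+\lceil s'/\lambda\rceil .
\]
At most $N/k^2$ variables are added to the bought set.
\end{lemma}

\begin{proof}
Let $B$, the sets $P$ and the sets $D_x$ be the bought set, packages and regions of the given summary.

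\emph{Step 1: the bought set.}
Let $\cF$ consist of the singletons $\{v\}$ such that $v\in V_i$ lies in some package. Run $\textsc{Greedy}(V_{i+1},\cF,k^{c+3})$, starting from $Z=\Sat_i(B)$. By Lemma~\ref{lem:greedy}, it picks at most $N/k^{c+2}$ nodes. For each of them, buy the support of one package that contains it, and call the enlarged bought set $B'$. Then $|B'\setminus B|\le N/k^2$, and the final set $Z$ satisfies
\[
\Sat_i(B)\subseteq Z\subseteq\Sat_i(B').
\]

\emph{Step 2: the regions.}
With respect to this final $Z$, define
\[
D'_x=\{g\in V_{i+1}: w(g,D_x)\ge1/k\}.
\]
Every node of $D_x$ has load less than $k^{c+3}$. By subadditivity,
\[
|D'_x|\le k\cdot\load(D_x)\le k\cdot k^s\cdot k^{c+3}=k^{s'}.
\]
To check (R), let $|S|\le k$ and $g\in\Sat_{i+1}(S)\setminus\Sat_{i+1}(B')$. Some clause of $g$ is disjoint from $\Sat_i(B')$ and is therefore open. Observation~\ref{obs:heavy}, applied to the regions $D_x$ with $x\in S$, shows that $g\in D'_x$ for some $x\in S$.

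\emph{Step 3: the packages.}
Put $R=k^{\lceil s'/\lambda\rceil}$. For every $x$ with $D'_x\neq\emptyset$, we grow a tree whose vertices are labeled by nonempty sets of gates. Its root has label $D'_x$. At a vertex with label $\cG$, we run $\textsc{Greedy}$ on $\cG$, starting afresh from $Z=\Sat_i(B)$. The family $\cF$ is now the list of packages of level $i$, and the threshold is
\[
\Delta=\frac{|\cG|}{Rk^a}.
\]
This run picks at most $Rk^{a+1}$ packages. Using its final set $Z$, we do two things.
\begin{itemize}
\item We create a new package, consisting of the gates of $\cG$ that have no open clause. Its support $T$ is the union of the supports of the packages picked. Then $|T|\le Rk^{a+1+c}=k^{c'}$. Since $Z\subseteq\Sat_i(B\cup T)$, every gate of the new package is satisfied by $B'\cup T$.
\item For each package $P$ of level $i$, we create a child with label
\[
\cG_P=\{g\in\cG: w(g,P)\ge k^{-a}\},
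\]
provided that this set is nonempty. We have $|\cG_P|\le k^a\load(P)<k^a\Delta=|\cG|/R$.
\end{itemize}
A label at depth $\lambda$ would have size less than $k^{s'}/R^\lambda\le1$, so all vertices have depth less than $\lambda$. The number of new packages is thus at most $N\sum_{j<\lambda}N^{aj}\le N^{\lambda a+1}$. This also gives the running time.

It remains to check (P). Let $|S|\le k$, and fix a family $\mathcal Q$ of at most $k^a$ packages of level $i$ that covers $\Sat_i(S)\setminus\Sat_i(B)$. Mark the roots of the trees of all $x\in S$. Then, recursively, mark every child $\cG_P$ of a marked vertex for which $P\in\mathcal Q$. At most $k\sum_{j<\lambda}k^{aj}\le k^{a'}$ vertices are marked.

Let $g\in\Sat_{i+1}(S)\setminus\Sat_{i+1}(B')$. By Step 2, $g$ lies in the label of a marked root. Take a deepest marked vertex whose label contains $g$. If $g$ had an open clause at the end of the run at this vertex, Observation~\ref{obs:heavy} applied to $\mathcal Q$ would place $g$ in a marked child. So $g$ has no open clause there, and it belongs to the package of this vertex. Hence the packages of the marked vertices cover the residual set.
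\end{proof}

Repeated use of Lemma~\ref{lem:advance} makes $a$ grow exponentially. The regions let us undo this growth at any time.

\begin{lemma}\label{lem:restart}
An $(a,c,s)$-summary can be turned into a $(1,c+s,s)$-summary of the same level, with the same bought set, in time $N^{O(a)}$.
\end{lemma}

\begin{proof}
Keep the regions, and use them as the new packages as well. For each node of $D_x$, take the support of one old package that contains it, and let the support of $D_x$ be the union of these sets. It has size at most $k^{s+c}$. There are at most $N$ regions, and (R) implies (P) with $a=1$.
\end{proof}

Algorithm~\ref{alg:main} alternates between $\ell$ applications of Lemma~\ref{lem:advance} and one application of Lemma~\ref{lem:restart}. We call each such round an \emph{epoch}; the last epoch may be incomplete.

\begin{algorithm}[t]
\caption{Approximation Algorithm for MMSA$_t$}\label{alg:main}
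\begin{algorithmic}
\State \textbf{Input:} a circuit with levels $V_0,\dots,V_t$
\State \textbf{let} $\ell=\lceil\sqrt t\,\rceil$, $\lambda=5\ell^2$, $\delta=\frac12(4\ell)^{-3\ell}$ and $k=\lceil N^\delta\rceil$
\State \textbf{start} with the $(1,0,0)$-summary of level $0$
\For{$i=1,\dots,t$}
  \State compute a summary of level $i$ by Lemma~\ref{lem:advance}
  \State \textbf{if} $\ell$ divides $i$ \textbf{then} replace the packages as in Lemma~\ref{lem:restart}
\EndFor
\State \textbf{if} $B$ satisfies the root \textbf{then return} $B$
\State \textbf{if} some package $P$ contains the root \textbf{then return} $B\cup T_P$
\State \textbf{return} $V_0$
\end{algorithmic}
\end{algorithm}

\begin{claim}\label{clm:epoch}
Suppose that an epoch starts with $a=1$ and $c,s\le M$, where $M\ge(\lambda+1)^\ell$. Then $a\le(\lambda+1)^\ell$ and $c,s\le8\ell M$ throughout the epoch, including after the restart.
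\end{claim}

\begin{proof}
We show by induction that after $j\le\ell$ steps,
\[
a\le(\lambda+1)^j,\qquad s\le(1+4j)M,\qquad c\le(1+2j/\ell)M .
\]
Assume these bounds for some $j<\ell$. The bound on $a'$ is immediate. Since $c\le3M$ and $M\ge4$,
\[
s'\le(1+4j)M+3M+4\le(1+4(j+1))M\le5\ell M.
\]
In particular, $s'/\lambda\le M/\ell$. Moreover, $a+2\le3(\lambda+1)^{\ell-1}\le M/\ell$, because $3\ell\le\lambda+1$. Therefore $c'\le c+(a+2)+s'/\lambda\le c+2M/\ell$, which completes the induction. The restart replaces $c$ by $c+s\le3M+5\ell M\le8\ell M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Instances whose size is below a constant depending on $t$ are solved exactly. We may thus assume that $N$ is large, and in particular that $k\ge1+\ln N$.

There are at most $\ell$ epochs, as $\ell^2\ge t$. Applying Claim~\ref{clm:epoch} to each of them, starting from $M=(\lambda+1)^\ell$, we find that the final summary has
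\[
c\le(8\ell)^\ell(5\ell^2+1)^\ell\le(4\ell)^{3\ell}=\frac1{2\delta}.
\]
So every support has size at most $k^{1/(2\delta)}\le2^{1/(2\delta)}\sqrt N$. Also, $|B|\le tN/k^2\le tN^{1-2\delta}$. If the algorithm returns $B$ or $B\cup T_P$, its output is therefore a solution of size at most $N^{1-\delta}\le N^{1-\delta}\opt$.

Otherwise, the root lies neither in $\Sat_t(B)$ nor in any package. By (P), no set of at most $k$ variables satisfies it. Then $\opt>k$, and $V_0$ is a solution of size at most $N\le N^{1-\delta}\opt$.

Finally, $a\le(\lambda+1)^\ell\le1/\delta$ at all times, so the running time is $N^{O(1/\delta)}$.
\end{proof}

\section{Hardness of Approximation for MMSA\texorpdfstring{$_t$}{t}}\label{sec:hard}

We first isolate the building block of the reduction.

\begin{definition}
A \emph{layer} of width $q$ is a sequence $f=(f_1,\dots,f_q)$ of monotone DNF formulas over the variable set $[q]$, each of which has the conjunction of all $q$ variables among its terms. Its \emph{size} is its total number of gates, wires and variables. For $Y\subseteq[q]$, let $f(Y)=\{u: Y\text{ satisfies }f_u\}$.

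The layer is \emph{expanding} if $|Y|\le q/2$ implies $|f(Y)|\le q/2$. It \emph{compresses} $S\subseteq[q]$ \emph{to size} $z$ if $S\subseteq f(Y)$ for some $Y$ with $|Y|\le z$.
\end{definition}

The all-variables term only ensures that our instances are feasible. It is false whenever $|Y|\le q/2$, and we omit it from the descriptions below. By a \emph{random circuit} we mean any probability distribution over circuits. Such circuits take as input a standard encoding of a layer.

\begin{lemma}\label{lem:layer}
Suppose that Assumption~\ref{as:prg} or Assumption~\ref{as:dvr} holds. Then there is an integer $C\ge12$ for which the following is true, with $\rho=1-1/C$. For every constant $\alpha\in(0,1]$ and every sufficiently large power of two $q$, there is a distribution $\cL(q,\alpha)$ on layers of width $q$ and size at most $q^C$, such that:
\begin{enumerate}
\item[(a)] A layer drawn from $\cL(q,\alpha)$ is expanding with probability $1-o(1)$.
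\item[(b)] For all constants $\theta,b>0$ there is a constant $\theta'>0$ such that the following holds for all sufficiently large $q$ and every $S\subseteq[q]$ with $|S|\le q^\alpha$. Suppose that a random circuit of size at most $q^b$ rejects, with probability at least $\theta$, each layer of size at most $q^C$ that compresses $S$ to size $q^{\rho\alpha}$. Then it rejects a layer drawn from $\cL(q,\alpha)$ with probability at least $\theta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Under both assumptions, we first write the $f_u$ as independent random DNFs over a set $W$ of at most $q^C$ auxiliary symbols, which we call \emph{atoms}. They will have the following property:
\begin{equation}\label{eq:sparse}
\text{any fixed set of at most $q$ atoms satisfies $f_u$ with probability at most $q^{-1/2}$.}
\end{equation}
We then replace each atom by the conjunction of $D=(C+1)\log q$ variables, chosen uniformly and independently from $[q]$. These choices are independent for different atoms, and independent of the formulas. Note that any $z$ atoms can be made true using at most $zD$ variables.

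\emph{Property (a) follows from \eqref{eq:sparse}.}
Fix $Y$ with $|Y|\le q/2$. It makes each atom true independently, with probability at most $2^{-D}$. So the probability that it makes more than $q$ atoms true is at most $(|W|2^{-D})^q\le q^{-q}$. Now condition on any choice of conjunctions for which it makes at most $q$ atoms true. By~\eqref{eq:sparse} and the independence of the formulas, $|f(Y)|>q/2$ has probability at most $2^qq^{-q/4}$. A union bound over the at most $2^q$ sets $Y$ proves (a).

\emph{Construction from a local generator.}
Let $F=F_k$ have locality $r$ and $k^5$ outputs, where $k=\lceil q^{\alpha/2}\rceil$. Put $m=(r+1)\log q$ and $C=\max\{12,\,r(r+1)+2\}$. The atoms are the pairs $(i,\sigma)\in[k]\times\{0,1\}^m$. We think of $\sigma$ as the list of the $i$-th bits of $m$ seeds.

For each $u\in[q]$, choose $e_u\in[k^5]$ and $\beta_u\in\{0,1\}^m$ uniformly and independently. Write output $e_u$ of $F$ as $p_u(x_{i_1},\dots,x_{i_r})$, for a predicate $p_u$ and distinct positions $i_1,\dots,i_r$. The formula $f_u$ has the term
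\[
(i_1,\sigma_1)\wedge\dots\wedge(i_r,\sigma_r)
\]
for every tuple such that $p_u$, applied coordinatewise to $\sigma_1,\dots,\sigma_r$, gives $\beta_u$. There are at most $2^{rm}=q^{r(r+1)}$ such terms, so the layer has size at most $q^C$ for large $q$. A set of $q$ atoms contains at most $q^r$ tuples, and each tuple is a term for only one value of $\beta_u$. Hence the probability in~\eqref{eq:sparse} is at most $q^r2^{-m}=1/q$.

To prove (b), fix $S$. For strings $y^1,\dots,y^m\in\{0,1\}^{k^5}$, let $f[y]$ be the layer sampled as above, except that $\beta_u=(y^1_{e_u},\dots,y^m_{e_u})$ for all $u\in S$. We compare two cases.
\begin{itemize}
\item Suppose that $y^j=F(x^j)$ for all $j$. The $k$ atoms $(i,(x^1_i,\dots,x^m_i))$ satisfy $f_u$ for every $u\in S$. So $f[y]$ compresses $S$ to size $kD\le q^{\rho\alpha}$, and it is rejected with probability at least $\theta$.
\item Suppose that the $y^j$ are uniform and independent. The indices $e_u$, $u\in S$, are distinct except with probability at most $|S|^2/k^5=o(1)$. When they are distinct, the $\beta_u$ are uniform and independent. So $f[y]$ is within statistical distance $o(1)$ of $\cL(q,\alpha)$.
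\end{itemize}
Once all other random choices are fixed, the outcome is computed from $y$ by a circuit of size $q^{O(1)}=k^{O(1)}$. Replace the $m=O(\log k)$ strings $F(x^j)$, with independent uniform seeds, by uniform strings one at a time. By Assumption~\ref{as:prg}, the rejection probability changes by $o(1)$ in total. Thus (b) holds with $\theta'=\theta/2$.

\emph{Construction from Dense-vs-Random.}
Let $C=12$, $n=q^5$ and $p=n^{-1/2}$. The atoms are the vertices in $[n]$. For each $u\in[q]$, sample an independent graph $G_u\sim G(n,p)$, and give $f_u$ the term $v\wedge v'$ for each edge $\{v,v'\}$ of $G_u$. Whatever the graphs are, the layer has size $O(qn^2D)\le q^{12}$. A set of $q$ vertices spans an edge of $G_u$ with probability at most $q^2p=q^{-1/2}$, which is~\eqref{eq:sparse}.

To prove (b), let $\kappa=\alpha/6$ and fix $S$. We may assume that $S$ is nonempty, since adding an element to an empty $S$ preserves the hypothesis of (b). Given a graph $G$ on $[n]$, we sample a layer $f[G]$ as follows. Assign each pair of vertices to an independent uniform $u\in S$, and put it in this $G_u$ exactly when it is an edge of $G$. Make all other choices as in $\cL(q,\alpha)$. Let $\pi(G)$ be the probability that the random circuit rejects $f[G]$.

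If $G\sim G(n,p)$, then $f[G]$ has distribution exactly $\cL(q,\alpha)$. If $G$ is $\kappa$-dense, then some set of at most $q^{5\alpha/6}$ vertices spans at least $q^{10\alpha/9}$ edges. Except with probability $q\exp(-q^{\alpha/9})=o(1)$, every $u\in S$ is assigned one of these edges. In that event, $f[G]$ compresses $S$ to size $Dq^{5\alpha/6}\le q^{\rho\alpha}$. Hence $\pi(G)\ge\theta/2$ for every $\kappa$-dense $G$.

Take $O(n^2/\theta^2)$ independent samples of all the random choices, including the choice of circuit. By Hoeffding's inequality and a union bound over all graphs, we can fix these samples so that the fraction of rejections is within $\theta/8$ of $\pi(G)$ for every $G$ simultaneously. This gives a deterministic circuit of size $n^{O(1)}$ that rejects $G$ exactly when this fraction is at least $\theta/4$. It rejects every $\kappa$-dense graph, and it accepts whenever $\pi(G)<\theta/8$.

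Let $\eta$ be the constant that Assumption~\ref{as:dvr} provides for $\kappa$ and this size bound, and put $\theta'=\eta\theta/8$. If the mean of $\pi(G)$ over $G\sim G(n,p)$ were less than $\theta'$, then by Markov's inequality our circuit would accept $G(n,p)$ with probability at least $1-\eta$. This contradicts the assumption, so the mean is at least $\theta'$, which proves (b).
\end{proof}

\paragraph{Stacks.}
Given layers $f^1,\dots,f^i$ of width $q$, their \emph{stack} is the monotone circuit on the variable set $[q]$ that is satisfied by $Y$ exactly when
\[
f^1(f^2(\cdots f^i(Y)\cdots))=[q].
\]
Its root is the AND of the $q$ formulas of $f^1$, and the variables of each layer are the formulas of the next one. It has $2i+1$ alternating levels of gates, beginning and ending with AND gates. The empty stack is the AND of all $q$ variables. Two facts are immediate from the definitions:
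\begin{itemize}
\item If all layers of a stack are expanding, then its optimum exceeds $q/2$.
\item If $S$ is a solution of a stack and $f$ compresses $S$ to size $z$, then appending $f$ gives a stack with optimum at most $z$.
\end{itemize}

\paragraph{Construction of the instance.}
Let $C$ and $\rho$ be as in Lemma~\ref{lem:layer}. Fix a constant $L$ such that $\eps=\rho^L<1/3$. Let $M=2^{zC^L}$ for a growing integer $z$, and put
\[
q_j=M^{\rho^{j-1}/C}\qquad(j=1,\dots,L).
\]
Each $q_j$ is a power of two and a fixed power of $M$. Summing the geometric series in the exponent gives
\begin{equation}\label{eq:geom}
q_1\cdots q_{j-1}\cdot q_j^C=M\quad\text{for every }j,\qquad\text{and}\qquad q_1\cdots q_L=M^{1-\eps}.
\end{equation}

An instance is specified by $L$ stacks $\Gamma_1,\dots,\Gamma_L$, where $\Gamma_j$ has $L$ layers of width $q_j$, each of size at most $q_j^C$. Start with $\Gamma_1$. For $j=2,\dots,L$ in turn, replace every variable of the current circuit by a fresh copy of $\Gamma_j$ on new variables. Each copy is attached through an OR gate of fan-in one. Call the resulting circuit $\Phi$.

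The gates of $\Phi$ alternate, and its depth is less than $2L(L+1)$. It contains $q_1\cdots q_{j-1}$ copies of $\Gamma_j$. By~\eqref{eq:geom}, it therefore has $O(L^2M)=O(M)$ gates, wires and variables. When the variables of a circuit are replaced by disjoint copies of $\Gamma_j$, making any one copy true costs exactly $\opt(\Gamma_j)$. Hence
\begin{equation}\label{eq:product}
\opt(\Phi)=\prod_{j=1}^L\opt(\Gamma_j).
\end{equation}

Order the $L^2$ layers by listing those of $\Gamma_1$ from top to bottom, then those of $\Gamma_2$, and so on. A \emph{prefix} is a choice of some initial segment of this list. Its \emph{random completion} draws the remaining layers independently, the $(i+1)$-st layer of $\Gamma_j$ being drawn from $\cL(q_j,\rho^i)$.

Call a prefix \emph{light} if, for every $j$, the stack formed by the chosen layers of $\Gamma_j$ has optimum at most $q_j^{\rho^i}$, where $i$ is the number of these layers. The empty prefix is light.

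\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose that instances of depth $2L(L+1)$ can be approximated in polynomial time within a factor of $N^{1-3\eps}$. If the algorithm is randomized, repeat it and fix its coins. In either case we obtain a deterministic circuit $\mathcal A$ of size $M^{O(1)}$ that takes the $L^2$ layers as input, runs the algorithm on $\Phi$, and rejects exactly when the solution found has size less than $M^{1-\eps}/2^L$.

If all layers are expanding, then $\opt(\Phi)>M^{1-\eps}/2^L$ by~\eqref{eq:geom} and~\eqref{eq:product}, so $\mathcal A$ accepts. By Lemma~\ref{lem:layer}(a),
\begin{equation}\label{eq:null}
\mathcal A\text{ rejects the random completion of the empty prefix with probability }o(1).
\end{equation}

We now prove the following statement by downward induction on $h=L^2,\dots,0$. There is a constant $\theta_h>0$ such that, for all sufficiently large $M$, the circuit $\mathcal A$ rejects the random completion of every light prefix of length $h$ with probability at least $\theta_h$.

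Let $h=L^2$. A light prefix is then a full instance with $\opt(\Phi)\le\prod_jq_j^{\eps}\le M^\eps$. The algorithm returns a solution of size $O(M^{1-3\eps})\cdot M^\eps$, which is less than $M^{1-\eps}/2^L$ for large $M$. So we can take $\theta_{L^2}=1$.

Now let $h<L^2$, and fix a light prefix of length $h$. Say that the next layer is the $(i+1)$-st layer of $\Gamma_j$. Let $S$ be an optimal solution of the stack formed by the first $i$ layers of $\Gamma_j$, so that $|S|\le q_j^{\rho^i}$. Consider the random circuit that takes a layer $f$ as input, appends it to the prefix, completes the result at random, and runs $\mathcal A$. Its size is $M^{O(1)}=q_j^{O(1)}$.

If $f$ compresses $S$ to size $q_j^{\rho^{i+1}}$, then the extended prefix is light. By the induction hypothesis, the random circuit rejects such an $f$ with probability at least $\theta_{h+1}$. We may thus apply Lemma~\ref{lem:layer}(b) with $\alpha=\rho^i$. It gives a constant $\theta_h>0$, independent of the prefix, such that $f\sim\cL(q_j,\rho^i)$ is rejected with probability at least $\theta_h$. This is the probability that $\mathcal A$ rejects the random completion of our prefix, so the induction step is complete.

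The case $h=0$ contradicts~\eqref{eq:null}. Hence MMSA$_t$ has no polynomial-time $N^{1-3\rho^L}$-approximation for any $t\ge2L(L+1)$. For large $t$, take $L=\lfloor\sqrt t/2\rfloor$. Then $2L(L+1)\le t$, and $3\rho^L\le2^{-c\sqrt t}$ for a constant $c>0$ that depends only on $C$.
\end{proof}

\end{document}
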